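\documentclass[12pt]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{mathpazo}
\usepackage{fullpage}

\newcommand{\tp}{\operatorname{tp}}
\newcommand{\acl}{\operatorname{acl}}
\newcommand{\dcl}{\operatorname{dcl}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\trdeg}{\operatorname{tr.deg}}
\newcommand{\alg}{{\operatorname{alg}}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\bG}{{\mathbf{G}}}
\newcommand{\bH}{{\mathbf{H}}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cF}{{\mathcal{F}}}
\newcommand{\cO}{{\mathcal{O}}}
\newcommand{\cU}{{\mathcal{U}}}
\newcommand{\cV}{{\mathcal{V}}}
\newcommand{\cX}{{\mathcal{X}}}
\newcommand{\cY}{{\mathcal{Y}}}
\newcommand{\cZ}{{\mathcal{Z}}}
\newcommand{\fg}{{\mathfrak{g}}}
\newcommand{\fh}{{\mathfrak{h}}}

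\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}

\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\newtheorem{conv}[thm]{Convention}

\theoremstyle{remark}
\newtheorem{Rk}[thm]{Remark}

\begin{document}

\title[A universal change of time]{A universal change of time for algebraic differential equations, and trivial types from Hodge loci}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For all $N$ and $\delta$ we write down a polynomial $T \in \ZZ[X_1,\ldots,X_N]$ with the following property. Distinct integral curves $x(t)$ of polynomial vector fields of degree at most $\delta$ on affine $N$-space, parametrized so that $T(x(t)) = t$, are algebraically independent of one another over $\CC(t)$. Nothing else is assumed about the vector fields or the curves. It follows that every algebraic ordinary differential equation without a rational first integral becomes minimal and geometrically trivial after an algebraic change of the independent variable. Applied to the differential equations of Noether-Lefschetz loci, the theorem produces trivial strongly minimal sets which fail to be $\aleph_0$-categorical although their nonalgebraic points satisfy no relations at all. These sets are orthogonal to the non-$\aleph_0$-categorical examples given by Schwarzian equations of Shimura varieties, and they come from variations of Hodge structures whose groups are not of Hermitian type.
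\end{abstract}

\maketitle

\section{Introduction}

Let $x_1(t), \ldots, x_m(t)$ be solutions of algebraic differential equations. The transcendence degree over $\CC(t)$ of the field which they generate is at most the sum of their separate transcendence degrees, and one expects equality unless there is a reason for it to fail. Theorems of Ax-Schanuel type list the possible reasons for equations which have a group behind them. For the exponential function the reasons are algebraic subgroups, and for period maps they are weakly special subvarieties~\cite{BaTs, BSCFN}.

Pila and Scanlon~\cite{PiSc} put such theorems to two uses. By writing differential equations for special subvarieties, they proved effective forms of the Zilber-Pink conjecture over function fields. They also showed that the Schwarzian equations of Shimura varieties give minimal types which are geometrically trivial and not $\aleph_0$-categorical. The first subject has since advanced a great deal, both in its geometric part~\cite{BKU, BaUr} and in its arithmetic part~\cite{OAI, Papas}, and we prove no new case of the Zilber-Pink conjecture here. The second belongs to a basic open problem about differentially closed fields. The nontrivial minimal types were classified by Hrushovski and Sokolovi\'c~\cite{HrSo}. Which equations are trivial, and which of these fail to be $\aleph_0$-categorical?

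We show that \emph{every} equation without a first integral is minimal and trivial for a suitable choice of the independent variable, and that one explicit choice serves for all equations of a given size. For positive integers $N$ and $\delta$, put $q := 80 N^2 \delta$ and $\ell_i := \sum_{j=1}^N i^{j-1} X_j$, and define
\begin{equation}
\label{eq:T}
T = T_{N,\delta} := \prod_{i=1}^{2N-1} \prod_{c=1}^{q} (\ell_i - c)^{3^{q(i-1)+c}} \in \ZZ[X_1,\ldots,X_N] \text{ .}
\end{equation}
In analytic terms our main result reads as follows (see Theorem~\ref{thm:main}).

\begin{thm}
\label{thm:intro}
Let $x_1, \ldots, x_m$ be distinct holomorphic maps from a disc in the $t$-plane to $\CC^N$ with $T(x_i(t)) = t$. Suppose that each $x_i$ parametrizes an integral curve of some polynomial vector field $v_i$ of degree at most $\delta$, in the sense that $x_i' = a_i \, v_i(x_i)$ for a scalar function $a_i$. Then
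$$\trdeg_{\CC(t)} \CC(x_1, \ldots, x_m) = \sum_{i=1}^m \trdeg_{\CC(t)} \CC(x_i) \text{ .}$$
\end{thm}

For example, the branches $x(t)$ of the equations $T_{2,1}(x, c e^x) = t$, taken for all $c \in \CC^\times$ together, are algebraically independent over $\CC(t)$. The theorem applies equally to linear equations, to Manin kernels, to the equations of modular functions and to the Lorenz system. Whatever relations hold among their solutions disappear when $T$ is used as the time. In particular, no property of the underlying foliation, other than having a first integral, can prevent an equation from being minimal and trivial (Corollary~\ref{cor:foliation}).

Since $T$ is a polynomial, algebraic integral curves give algebraic solutions, and this bears on $\aleph_0$-categoricity. It was long thought that trivial strongly minimal sets in differentially closed fields might all be $\aleph_0$-categorical. Freitag and Scanlon~\cite{FrSc} refuted this with the equation of the $j$-function. Casale, Freitag and Nagloo~\cite{CFN} extended the example to arithmetic Fuchsian groups and asked whether there are others, and examples from Shimura varieties followed in~\cite{PiSc, BSCFN}. In each of these the cause is an infinite supply of Hecke correspondences. We find that neither correspondences nor Shimura varieties are needed (see Theorem~\ref{thm:hodge} and Corollary~\ref{cor:surfaces}).

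\begin{thm}
\label{thm:intro-NL}
For each $d \geq 5$ there is a strongly minimal set $X$ of order $d^3 - 4d^2 + 6d - 4$, defined over $\CC(t)^\alg$, whose nonalgebraic points are independent and whose algebraic points parametrize infinitely many Noether-Lefschetz curves in a family of surfaces of degree $d$ in $\PP^3$. The set $X$ is trivial and not $\aleph_0$-categorical. It is orthogonal to every minimal type which is preserved by infinitely many finite correspondences, and so to the examples just mentioned.
\end{thm}

The proof of Theorem~\ref{thm:intro} uses no Ax-Schanuel theorem. Given two solutions, we consider the ratio $\rho$ of their speeds as a rational function on the Zariski closure of the curve which they trace out together. If $\rho$ has large height, then a count of polynomials shows that the solutions are independent. This count is an elementary case of the algebraicity criteria of Bost~\cite{Bost} and Bogomolov and McQuillan~\cite{BoMc}. If $\rho$ has small height, then the shape of $T$ forces the two solutions to coincide, by an argument modelled on Nevanlinna's five value theorem~\cite{Nev}. To pass from two solutions to any number we follow Freitag, Jaoui and Moosa~\cite{FJM}, and we remove the exceptional case in their method by showing that the fibres of $T$ over nonzero values contain no rational curves.

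Equations with independent solutions go back to Rosenlicht~\cite{Ros}. Hrushovski and Itai~\cite{HrIt} studied them in order one, and Nagloo and Pillay~\cite{NaPi} found them among the generic Painlev\'e equations. The earlier results closest to ours in scope are those of DeVilbiss and Freitag~\cite{DeFr}, who prove strong minimality for generic equations of large degree, and of Jaoui~\cite{Jaoui}, who proves strong minimality and triviality for generic vector fields. There the whole equation is generic, and with it the foliation. Here the foliation is prescribed and may be as special as we like, the polynomial $T$ has integer coefficients, and the conclusion covers every solution. It is the freedom to prescribe the foliation that leads to Theorem~\ref{thm:intro-NL}.

In Section~\ref{sec:notation} we fix notation. Section~\ref{sec:two} treats pairs of solutions, and Section~\ref{sec:trivial} completes the proof of Theorem~\ref{thm:intro}. In Section~\ref{sec:hodge} we take up, in the manner of~\cite{PiSc}, the differential equations satisfied by Hodge loci.

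\section{Notation, heights and derivations}
\label{sec:notation}

\begin{conv}
We work in a sufficiently saturated differentially closed field $\cU$ of characteristic zero, with derivation $f \mapsto f'$ and field of constants $C$. We regard $\CC$ as a small subfield of $C$ and fix $t \in \cU$ with $t' = 1$. Parameter fields for types are small. A polynomial vector field is a tuple $v \in C[X_1,\ldots,X_N]^N$, and $vP$ denotes the derivative of the polynomial $P$ along $v$.
\end{conv}

We fix $N$ and $\delta$, and take $q$, $\ell_i$ and $T$ as in~\eqref{eq:T}. Note that $T(0) \neq 0$ and that any $N$ of the forms $\ell_1, \ldots, \ell_{2N-1}$ are linearly independent.

\begin{Def}
\label{def:X}
We let $\cX$ be the set of $x \in \cU^N$ such that $T(x) = t$ and $x' = a \, v(x)$ for some $a \in \cU$ and some polynomial vector field $v$ of degree at most $\delta$.
\end{Def}

Differentiating $T(x) = t$ gives $a \cdot (vT)(x) = 1$. Thus $a$ is a nonzero element of $C(x)$, and $C(x)$ is a differential field containing $t$.

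For the rest of this section, $k$ is an algebraically closed field of characteristic zero and $K = k(w_1, \ldots, w_n)$ is a proper extension of $k$, given with its generators $w$.

\begin{Def}
\label{def:height}
Let $Z$ be the normalization of the closure in $\PP^n$ of the locus of $w$ over $k$. For a prime divisor $D$ of $Z$, let $\deg D > 0$ be its degree for the pullback of $\cO(1)$. For a tuple $f = (f_1, \ldots, f_m)$ from $K$ we put
$$\lambda_D(f) := \max \{ 0, -\ord_D f_1, \ldots, -\ord_D f_m \} \quad \text{ and } \quad h(f) := \sum_D \lambda_D(f) \deg D \text{ .}$$
\end{Def}

Principal divisors have degree zero. So for a single nonzero $f$, the height $h(f)$ is the degree of the divisor of zeros of $f$, and it is positive unless $f \in k$. We have $h(f - c) = h(f)$ for $c \in k$ and $h(f^j) = j \, h(f)$ for $j \geq 0$. If $P$ and $Q$ are polynomials over $k$ of degree at most $m$ with $Q(w) \neq 0$, then
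\begin{equation}
\label{eq:ratio}
h(P(w)/Q(w)) = \sum_D \max \{ -\ord_D P(w), -\ord_D Q(w) \} \deg D \leq m \, h(w) \text{ .}
\end{equation}

\begin{Def}
Let $\partial$ be a nonzero $k$-derivation of $K$. For a prime divisor $D$ of $Z$ we put
$$\tau_D := \max \{ \ord_D f - \ord_D \partial f ~:~ f \in K, ~\partial f \neq 0 \} \text{ .}$$
\end{Def}

The maximum exists because the local ring $\cO_D$ is a localization of a finitely generated algebra, so that $\ord_D$ is bounded below on $\partial \cO_D$. The next lemma says that when $\tau_D$ is large, the derivation is transverse to $D$.

\begin{lem}
\label{lem:transverse}
If $\tau_D > \lambda_D(\partial w)$, then $\ord_D f = \tau_D + \ord_D \partial f$ for every $f \in K^\times$ with $\ord_D f \neq 0$.
\end{lem}

\begin{proof}
Let $\pi$ be a uniformizer of $\cO_D$ and put $\partial_D := \pi^{\tau_D} \partial$. Then $\ord_D \partial_D f \geq \ord_D f$ for all $f$, so $\partial_D$ induces a derivation of the residue field $k(D)$.

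Put $w_0 := 1$ and choose $j$ with $\ord_D w_j$ least. The quotients $w_i/w_j$ lie in $\cO_D$, and $k(D)$ is algebraic over the field generated by their residues because $Z \to \PP^n$ is finite. As $\ord_D w_j \leq 0$, the function
$$\partial (w_i/w_j) = w_j^{-1} \bigl( \partial w_i - (w_i/w_j) \, \partial w_j \bigr)$$
has order at least $-\lambda_D(\partial w) > -\tau_D$. Hence the induced derivation of $k(D)$ is zero.

Writing $f = u \pi^m$ with $u$ a unit, we conclude that $\partial_D f / f \equiv m \, \partial_D \pi / \pi$ modulo $\pi$. By the definition of $\tau_D$, the left side is a unit for some $f$. So $\partial_D \pi / \pi$ is a unit, and $\partial_D f / f$ is a unit whenever $m \neq 0$.
\end{proof}

\section{Pairs of integral curves}
\label{sec:two}

We begin with the only property of $T$ that we shall use. Heights on $k(x,y)$ are always taken with respect to the generators $w = (x,y)$.

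\begin{prop}
\label{prop:unique}
Let $k$ be algebraically closed of characteristic zero and let $K = k(x,y) \neq k$, where $x$ and $y$ are distinct $N$-tuples with $T(x) T(y) \neq 0$. Suppose that $K$ has a derivation $\partial$ with field of constants $k$ for which
$$h(\partial x, \partial y) \leq 2 \delta \, h(x,y) \text{ .}$$
Then $T(x)/T(y) \notin k$.
\end{prop}

\begin{proof}
Suppose that $T(x)/T(y) \in k$, and put $H := h(x,y) > 0$. Let $I$ be the set of $i$ with $\ell_i(x) \neq \ell_i(y)$. At most $N-1$ of the forms vanish at $x - y$, so $|I| \geq N$. Let $\cZ$ be the set of nonconstant functions among the $\ell_i(x)$ and $\ell_i(y)$ with $i \in I$. The coordinates of $x$ and $y$ are linear combinations of $2N$ of these $\ell_i(x)$ and $\ell_i(y)$, so some $z_0 \in \cZ$ has
\begin{equation}
\label{eq:z0}
h(z_0) \geq H/(2N) \text{ .}
\end{equation}

For each prime divisor $D$, let $E_D \geq 0$ be the largest of the numbers
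$$\lambda_D(\partial x, \partial y), \qquad \ord_D \partial z \quad (z \in \cZ), \qquad \ord_D \ell_i(x-y) \quad (i \in I) \text{ .}$$
For $z \in \cZ$ we have $\partial z \neq 0$ and $\lambda_D(\partial z) \leq \lambda_D(\partial x, \partial y)$. Hence $|\ord_D \partial z| \leq E_D$ and $h(\partial z) \leq 2 \delta H$. Also $h(\ell_i(x-y)) \leq H$. Therefore
\begin{equation}
\label{eq:E}
\sum_D E_D \deg D \leq 2 \delta H + 2(2N-1) \cdot 2 \delta H + (2N-1) H < 10 N \delta H \text{ .}
\end{equation}

We claim that $\ord_D (z_0 - c) \leq 4 E_D$ for every $D$ and every $c \in \{1, \ldots, q\}$. Suppose that this fails for some $D$ and $c$, and write $\tau := \tau_D$. Since $\ord_D(z_0 - c) \leq \tau + \ord_D \partial z_0 \leq \tau + E_D$, we have $\tau > 3 E_D$. So Lemma~\ref{lem:transverse} applies at $D$. For $i \in I$ and $1 \leq c \leq q$ put
$$\alpha_{ic} := \ord_D(\ell_i(x) - c) \quad \text{ and } \quad \beta_{ic} := \ord_D(\ell_i(y) - c) \text{ .}$$
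By the lemma, each of these numbers is either zero or of the form $\tau + \ord_D \partial z$ with $z \in \cZ$, and in the latter case it lies strictly between $2\tau/3$ and $4\tau/3$. They are not all zero. Moreover, $\alpha_{ic}$ and $\beta_{ic}$ are never both nonzero, since that would give $\ord_D \ell_i(x-y) > 2\tau/3 > E_D$.

The factors with $i \notin I$ cancel in $T(x)/T(y)$, so
$$\sum_{i \in I} \sum_{c=1}^q 3^{q(i-1)+c} (\alpha_{ic} - \beta_{ic}) = \ord_D \bigl( T(x)/T(y) \bigr) = 0 \text{ .}$$
The powers of $3$ in this sum are distinct. Let $3^n$ be the largest one which occurs in a nonzero term. That term has absolute value greater than $3^n \cdot 2\tau/3$, while the absolute values of the others add up to less than $(3^n/2) \cdot 4\tau/3$. This contradiction proves the claim.

At a given $D$, the function $z_0 - c$ vanishes for at most one $c$. Adding the degrees of the divisors of zeros of $z_0 - 1, \ldots, z_0 - q$ and using~\eqref{eq:E}, we obtain
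$$q \, h(z_0) \leq 4 \sum_D E_D \deg D < 40 N \delta H \text{ .}$$
With~\eqref{eq:z0} this gives $q < 80 N^2 \delta$, contrary to the choice of $q$.
\end{proof}

Taking $y = 0$ gives two consequences for a single curve.

\begin{cor}
\label{cor:one-curve}
\begin{enumerate}
\item Let $k$ be algebraically closed of characteristic zero and let $b \in k^\times$. Every rational map over $k$ from an affine space to the hypersurface $T = b$ is constant.
\item If $x \in \cU^N \smallsetminus C^N$ satisfies $x' = v(x)$, where $v$ has degree at most $\delta$, and $T(x) \neq 0$, then $(vT)(x) \neq 0$.
\end{enumerate}
\end{cor}

\begin{proof}
For (1), restrict a nonconstant map to a general line. This gives a tuple $x$ with $T(x) = b$ for which, by L\"uroth's theorem, the model $Z$ of $k(x)$ is $\PP^1$. Let $\partial$ be a nonzero regular vector field on $Z$. It creates no poles and raises the order of a pole by at most one, so $h(\partial x) \leq 2 h(x)$. This contradicts Proposition~\ref{prop:unique}.

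For (2), we have $h(x') \leq \delta \, h(x)$ on $C(x)$. So $T(x) \notin C$, that is, $(vT)(x) = T(x)' \neq 0$.
\end{proof}

The height hypothesis of Proposition~\ref{prop:unique} holds for two integral curves when the ratio of their speeds has small height. The next proposition deals with the opposite case.

\begin{prop}
\label{prop:count}
Let $x, y \in \cU^N$ satisfy $x' = a_1 v_1(x)$ and $y' = a_2 v_2(y)$, where $a_1, a_2 \in \cU^\times$ and $v_1, v_2$ have degree at most $\delta$. Suppose that $K := C(x,y) \neq C$, that $\rho := a_2/a_1$ lies in $K$, and that $h(\rho) > \delta \, h(x,y)$. Then
$$\trdeg_C K \geq \trdeg_C C(x) + \trdeg_C C(y) - 1 \text{ .}$$
\end{prop}

\begin{proof}
Let $R := C[x] \otimes_C C[y]$, let $\mu : R \to K$ be the multiplication map, and let $R_m \subseteq R$ be the span of the monomials of total degree at most $m$ in the $2N$ generators. The derivation $f \mapsto f'/a_1$ preserves $C[x]$ and the derivation $f \mapsto f'/a_2$ preserves $C[y]$. Acting on the respective factors, they give commuting derivations $\partial_1$ and $\partial_2$ of $R$ which take $R_m$ into $R_{m + \delta}$. For $P \in R$ we have
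\begin{equation}
\label{eq:chain}
\mu(P)'/a_1 = \mu(\partial_1 P) + \rho \, \mu(\partial_2 P) \text{ .}
\end{equation}

Let $P \in R_m$ be nonzero. Write $P = \sum_{\nu=1}^n f_\nu \otimes g_\nu$ with the $f_\nu$ linearly independent over $C$, and likewise the $g_\nu$. The matrix $\bigl( \mu(\partial_1^i \partial_2^j P) \bigr)_{0 \leq i,j < n}$ is the product of the Wronskian matrix of the $f_\nu$ and the transposed Wronskian matrix of the $g_\nu$, for our two derivations of $\cU$. Both derivations have $C$ as their field of constants, so this matrix is invertible. Hence there is a least $e = e(P)$ for which the elements
$$c_j := \mu(\partial_1^{e-j} \partial_2^j P) \qquad (0 \leq j \leq e)$$
are not all zero.

For $j < e$, apply~\eqref{eq:chain} to $\partial_1^{e-1-j} \partial_2^j P$, whose image under $\mu$ is zero. This gives $c_j = -\rho \, c_{j+1}$. So $c_e \neq 0$ and $c_0/c_e = (-\rho)^e$. Both $c_0$ and $c_e$ are polynomials of degree at most $m + e\delta$ in $(x,y)$, and~\eqref{eq:ratio} yields
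$$e \, h(\rho) \leq (m + e \delta) \, h(x,y) \text{ .}$$
By hypothesis it follows that $e(P) \leq \kappa m$ for an integer $\kappa$ independent of $m$ and $P$.

Let $R_m^e$ be the subspace of $R_m$ consisting of $0$ and the $P$ with $e(P) \geq e$. We have shown that $R_m^{\kappa m + 1} = 0$ and that the linear map $P \mapsto \mu(\partial_2^e P)$ embeds $R_m^e / R_m^{e+1}$ in $\mu(R_{m + e\delta})$. Therefore
$$\dim_C R_m \leq (\kappa m + 1) \dim_C \mu(R_{(1 + \kappa \delta) m}) \text{ .}$$
As $m \to \infty$, the left side grows like a polynomial of degree $\trdeg_C C(x) + \trdeg_C C(y)$ and the right side like a polynomial of degree $\trdeg_C K + 1$.
\end{proof}

\begin{cor}
\label{cor:two}
If $x$ and $y$ are distinct points of $\cX$, then
$$\trdeg_{C(t)} C(x,y) = \trdeg_{C(t)} C(x) + \trdeg_{C(t)} C(y) \text{ .}$$
\end{cor}

\begin{proof}
Write $x' = a_1 v_1(x)$ and $y' = a_2 v_2(y)$ as in Definition~\ref{def:X}, so that $\rho := a_2/a_1$ lies in $K := C(x,y)$. The derivation $\partial f := f'/a_1$ of $K$ has field of constants $C$ and satisfies $\partial x = v_1(x)$ and $\partial y = \rho \, v_2(y)$. Thus $h(\partial x, \partial y) \leq \delta \, h(x,y) + h(\rho)$. Since $T(x)/T(y) = 1$, Proposition~\ref{prop:unique} shows that $h(\rho) > \delta \, h(x,y)$. Now Proposition~\ref{prop:count} gives one inequality, and the other is obvious.
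\end{proof}

\section{Minimality and triviality}
\label{sec:trivial}

Our reference for stability theory is~\cite{GST}. A type is \emph{minimal} if it is stationary of Lascar rank one. A minimal type is \emph{trivial} if every pairwise independent set of its realizations is independent. The \emph{order} of $\tp(a/A)$ is the transcendence degree over $A$ of the differential field generated by $a$. We collect the standard results which we need.

\begin{fact}
\label{fact:stability}
Let $A \subseteq \cU$ be an algebraically closed differential field and let $p = \tp(a/A)$ be nonalgebraic of finite order.
\begin{enumerate}
\item The type $p$ is nonorthogonal to some minimal type. A minimal type orthogonal to $C$ is one-based. If it is also nontrivial, then it is nonorthogonal to the Manin kernel of a simple abelian variety which does not descend to $C$. Such a kernel is a strongly minimal group containing all of the torsion points, and two such kernels are nonorthogonal exactly when the abelian varieties are isogenous~\cite{HrSo}.
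\item If $p$ is nonorthogonal to a member of an $A$-invariant family $\Sigma$ of types, then there is $e \in \dcl(Aa) \smallsetminus \acl(A)$ for which $\tp(e/A)$ is $\Sigma$-internal~\cite[Section 7.4]{GST}.
\item A type internal to a family of one-based types is one-based~\cite{Wag}.
\item Let $p$ be internal to the $A$-definable set $G$. The automorphisms of $\cU$ fixing $A \cup G$ pointwise induce on $p(\cU)$ a faithful $A$-definable action of an $A$-definable group, the \emph{binding group}. It is definably isomorphic to a group interpretable in $G$, and its orbits on tuples are the types over $A \cup G$~\cite[Section 7.4]{GST}.
\item If two minimal types over $A$ are nonorthogonal and one is trivial, then so is the other, and they have realizations which are interalgebraic over $A$~\cite[Section 2.5]{GST}.
\end{enumerate}
\end{fact}

The following lemma is a version of the argument of Freitag, Jaoui and Moosa~\cite{FJM}. We include a proof because we need the exceptional case in a geometric form.

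\begin{lem}
\label{lem:pairs}
Let $A$ and $p$ be as in Fact~\ref{fact:stability}. Suppose that any two distinct realizations $a$ and $b$ of $p$ are independent over $A$, and that $(a,b)$ is independent from $C$ over $A$. Then one of the following holds.
\begin{enumerate}
\item The type $p$ is minimal and trivial.
\item There are an algebraically closed field $F \supseteq A$ and a realization $a$ of $p$ such that $F(a) \neq F$ and $F(a)$ embeds over $F$ in a purely transcendental extension of $F$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $a$ realize $p$. If $e \in \dcl(Aa) \smallsetminus \acl(A)$, then $a \in \dcl(Ae)$. Indeed, a second realization $b$ of $\tp(a/Ae)$ would have $e \in \dcl(Ab)$, and so would depend on $a$. By Fact~\ref{fact:stability}(2), the type $p$ is therefore internal to every $A$-invariant family to which it is nonorthogonal.

Suppose first that $p$ is nonorthogonal to $C$, and hence $C$-internal. By hypothesis, all pairs of distinct realizations of $p$ have the same type over $A \cup C$. So the binding group acts doubly transitively on $p(\cU)$. Over some algebraically closed differential field $F \supseteq A$, this action is definably isomorphic to a faithful action of an algebraic group $B$ on a variety $W$ in the constants. As $p$ is stationary and nonalgebraic, $W$ is irreducible of positive dimension. The complement of the diagonal in $W^2$ is then irreducible, so the identity component $B^0$ is doubly transitive as well. It follows that $B^0$ has trivial centre and is therefore linear. Thus $B^0$ is a rational variety and $W$ is unirational. The realization of $p$ corresponding to a point of $W(C)$ generic over $F$ satisfies (2).

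Suppose from now on that $p$ is orthogonal to $C$. It is then internal to the family of $A$-conjugates of a one-based minimal type, and so it is one-based. Let $p_1$ be a nonalgebraic stationary extension of $p$, and let $a$ and $b$ be distinct realizations of $p_1$. The canonical base of $p_1$ lies in $\acl(Aa) \cap \acl(Ab) = A$, so $p_1$ does not fork over $A$. Hence $p$ is minimal.

Assume that $p$ is nontrivial, so that it is nonorthogonal to the Manin kernel $G$ of a simple abelian variety. All $A$-conjugates of this abelian variety are isogenous. Once a polarization is chosen, its moduli point thus has only countably many conjugates over $A$, and so we may take the variety to be defined over $A$. Then $p$ is $G$-internal. There are two cases.

Suppose that $a \in \acl(A, g_1, \ldots, g_n)$ with $g_i \in G$ and $n$ least. Then $g_1, \ldots, g_{n-1}$ are independent generic points of $G$ over $Aa$. Since the torsion subgroup is infinite, we may replace them by torsion points, and $g_n$ by some $g \in G$, in a formula which makes $a$ algebraic over them. So $a$ and $g$ are interalgebraic over $A$. For each $m \geq 1$ there is an automorphism over $A$ taking $g$ to $mg$. It takes $a$ to a realization of $p$ in $\acl(Aa)$, which can only be $a$. So $g$ has infinitely many conjugates over $Aa$, a contradiction.

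Suppose instead that $a \notin \acl(A \cup G)$. The binding group $B$ is then infinite. Its identity component is a connected group interpretable in the one-based group $G$, so it is commutative and definably isogenous to a positive power of $G$. Hence for some $m$ its $m$-torsion subgroup is finite and nontrivial. A nonidentity element $\gamma$ of this subgroup is defined over $A$ and moves some realization $b$ of $p$. Then $b$ and $\gamma b$ are distinct and dependent, which is again a contradiction.
\end{proof}

\begin{thm}
\label{thm:main}
\begin{enumerate}
\item Let $C_0 \subseteq C$ be small and algebraically closed, and put $A := C_0(t)^\alg$. Let $x \in \cX$ be given by a vector field defined over $C_0$. If $x$ is not algebraic over $A$ and is independent from $C$ over $A$, then $\tp(x/A)$ is minimal and trivial.
\item If $x_1, \ldots, x_m$ are distinct points of $\cX$, then
$$\trdeg_{C(t)} C(x_1, \ldots, x_m) = \sum_{i=1}^m \trdeg_{C(t)} C(x_i) \text{ .}$$
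\end{enumerate}
\end{thm}

\begin{proof}
Let $a$ and $b$ be distinct realizations of types as in (1), not necessarily of the same type. They lie in $\cX$, the fields $A(a)$ and $A(b)$ are differential fields, and each of $a$ and $b$ is independent from $C$ over $A$. By Corollary~\ref{cor:two},
$$\trdeg_A A(a,b) \geq \trdeg_{C(t)} C(a,b) = \trdeg_A A(a) + \trdeg_A A(b) \text{ .}$$
Equality must hold. So $a$ and $b$ are independent over $A$, and $(a,b)$ is independent from $C$ over $A$.

Thus Lemma~\ref{lem:pairs} applies to $\tp(x/A)$. Its second alternative would give a nonconstant rational map over $F$ from an affine space to the hypersurface $T = t$, which Corollary~\ref{cor:one-curve}(1) excludes. This proves (1).

For (2), choose $C_0$ so that the vector fields and the locus of $(x_1, \ldots, x_m)$ over $C$ are defined over $C_0$. The whole tuple is then independent from $C$ over $A$, and it suffices to show that the $x_i$ are independent over $A$. We may discard those which are algebraic over $A$. The others are pairwise independent and realize trivial minimal types. In a smallest dependent subset, the types would be pairwise nonorthogonal. By Fact~\ref{fact:stability}(5), its members would be interalgebraic over $A$ with realizations of one trivial type, and so two of them would be dependent. Hence there is no dependent subset.
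\end{proof}

Theorem~\ref{thm:intro} follows. The field $\CC(x_1, \ldots, x_m)$ considered there is a differential field with constants $\CC$. It embeds in $\cU$ over $\CC(t)$, and its image is linearly disjoint from $C$ over $\CC$.

\begin{Rk}
We have not tried to keep the degree of $T$ small. For $N \geq 2$ some dependence on $\delta$ is unavoidable. If $T(x) = t$ and $\CC(x)$ is a differential field of transcendence degree $N$, then another solution $y$ of $T(y) = t$ in $\CC(x)^\alg$, chosen with algebraically independent coordinates, is in general an integral curve only of a multivalued vector field of large degree. The height inequality in Proposition~\ref{prop:unique} is what rules out pairs of this kind.
\end{Rk}

We now apply the theorem to one foliation at a time. Let $Y$ be a smooth irreducible complex affine variety with a nowhere vanishing vector field $v$. Every algebraic foliation by curves has this form on a dense open set. Embed $Y$ as a closed subvariety of some $\Aff^N$ passing through the origin, extend $v$ to a polynomial vector field, choose $\delta \geq 1$ bounding its degree, and take $T = T_{N,\delta}$. Then $T$ is not identically zero on $Y$. We put
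$$X_Y := \{ x \in Y(\cU) ~:~ T(x) = t, ~ (vT)(x) \neq 0, ~ x' = v(x)/(vT)(x) \} \subseteq \cX \text{ .}$$
By an \emph{invariant subvariety} of $Y$ we mean an irreducible closed subvariety to which $v$ is tangent.

\begin{cor}
\label{cor:foliation}
Suppose that $\dim Y \geq 2$ and that $v$ has no nonconstant rational first integral. Put $A := \CC(t)^\alg$.
\begin{enumerate}
\item There are points of $X_Y$ whose locus over $\CC$ is $Y$. Their types over $A$ are minimal and trivial, of order $\dim Y - 1$, and any set of such points is independent over $A$.
\item Suppose that every proper invariant subvariety of $Y$ is a curve. Then $X_Y$ is a finite union of conjugate strongly minimal sets defined over $A$. Each of them has infinitely many points algebraic over $A$ if and only if $Y$ has infinitely many invariant curves.
\end{enumerate}
\end{cor}

\begin{proof}
The locus over $\CC$ of a point of $X_Y$ is an invariant subvariety not contained in $\{T = 0\}$, and it determines the type of the point over $\CC(t)$. Conversely, let $W$ be such a subvariety. It has positive dimension since $v$ has no zeros. Embedding $(\CC(W), v)$ in $\cU$ and using Corollary~\ref{cor:one-curve}(2), we see that $vT$ is not identically zero on $W$. Embedding $(\CC(W), v/vT)$ in $\cU$ with $T \mapsto t$ then gives a point of $X_Y$ with locus $W$. This point is algebraic over $A$ exactly when $W$ is a curve.

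If $x \in X_Y$ has locus $Y$, then the constants of $\CC(x)$ are $\CC$, so $x$ is independent from $C$ over $A$. Now (1) follows from Theorem~\ref{thm:main}.

Under the hypothesis of (2), there is just one nonalgebraic type over $\CC(t)$ in $X_Y$. Its extensions to $A$ correspond to the components over $A$ of $Y \cap \{T = t\}$, which are conjugate over $\CC(t)$. The intersection of $X_Y$ with one component has a unique nonalgebraic type over $A$. That type is minimal, so the intersection is strongly minimal. Finally, each invariant curve not contained in $\{T = 0\}$ contributes a finite nonempty set of algebraic points. The invariant curves contained in $\{T = 0\}$ are finite in number, because each component of the Zariski closure of their union is a proper invariant subvariety.
\end{proof}

\begin{Rk}
By Theorem~\ref{thm:main}(2) and Fact~\ref{fact:stability}(5), different foliated subvarieties of $\Aff^N$, with the same $\delta$, give orthogonal types. Note also that the hypotheses of Corollary~\ref{cor:foliation}(2) hold, on a suitable open set, for the foliation underlying any strongly minimal set over $\CC(t)$ which is orthogonal to $C$. Even a Manin kernel thus turns into a trivial strongly minimal set when its independent variable is changed.
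\end{Rk}

\section{Strongly minimal sets from Hodge loci}
\label{sec:hodge}

Let $\VV$ be a polarized variation of integral Hodge structures of weight two on a smooth irreducible quasi-projective variety $S$. We write $\cV \supseteq F^1 \supseteq F^2$ for the associated algebraic flat bundle and its Hodge filtration, $V$ for a fibre of $\VV_\CC$, and $Q$ for the polarization, with the sign chosen so that $Q$ is positive on real classes of type $(1,1)$. Put $b := \dim V$, $g := h^{2,0}$ and $\bG := \SO(V)$. For $z \in F^1_s$, the connection induces a linear map $\theta_z : T_s S \to \cV_s / F^1_s$, which depends only on $z$ modulo $F^2_s$.

\begin{Def}
We say that $\VV$ is \emph{suitable} if $g \geq 1$, $h^{1,1} \geq 3$ and the following hold.
\begin{enumerate}
\item The dimension of $S$ is $g + 1$, and the period map is generically an immersion.
\item The monodromy group is a Zariski dense subgroup of $\bG$.
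\item The map $\theta_z$ is surjective for some $s \in S$ and $z \in F^1_s$.
\end{enumerate}
\end{Def}

A class must satisfy $g$ equations in order to lie in $F^1$, so Hodge loci in $S$ are expected to be curves. Condition (3) is Green's criterion for their density~\cite[Section 5.3.4]{Voi}.

Assume that $\VV$ is suitable. As in~\cite{PiSc}, we obtain a differential equation for the Hodge loci by allowing complex classes in place of rational ones. Let
$$\cY := \{ (s,z) ~:~ z \in F^1_s, ~ Q(z,z) = 1, ~ \theta_z \text{ is surjective} \} \text{ .}$$
This is a smooth irreducible variety of dimension $b$. A local flat trivialization of $\cV$ gives a map $\phi$ from an open part of $\cY$ to the quadric $\{ Q(z,z) = 1 \} \subseteq V$. By the surjectivity of $\theta_z$, it is a submersion, and its fibres have dimension one. Their tangent lines form an algebraic foliation $\cF$ of $\cY$. We call a leaf a \emph{Hodge leaf} if $z$ is proportional to a rational class along it. By the theorem of Cattani, Deligne and Kaplan~\cite{CDK}, the Hodge leaves form a countable set of algebraic curves.

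\begin{lem}
\label{lem:dense}
The union of the Hodge leaves is Zariski dense in $\cY$.
\end{lem}

\begin{proof}
This is Green's argument. Real classes are Zariski dense among the classes of type $(1,1)$, so $\cY$ has a point at which $z$ is real. Near this point $\phi$ is a submersion onto a neighbourhood of a real point of the quadric. Multiples of rational vectors are dense in the real quadric. So a holomorphic function vanishing on the Hodge leaves vanishes on the preimage of the real quadric, and hence identically.
\end{proof}

To control the other leaves we use monodromy. Let $\check{D}$ be the variety of isotropic $g$-planes in $V$. For $z$ with $Q(z,z) = 1$, let $\check{D}_z \subseteq \check{D}$ consist of the planes contained in $z^\perp$. It is smooth and irreducible of codimension $g$. Along the leaf through $(s,z)$, parallel transport of $F^2$ to $V = \cV_s$ defines a germ in $\check{D}_z$, which we call the \emph{period curve} of the leaf.

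\begin{fact}
\label{fact:hodge}
Let $S_1 \subseteq S$ be smooth, irreducible and locally closed, let $s \in S_1$, and let $\bH \leq \bG$ be the identity component of the Zariski closure of the monodromy group of $S_1$.
\begin{enumerate}
\item The group $\bH$ is semisimple, defined over $\QQ$, and normal in the generic Mumford-Tate group of $S_1$. Its Lie algebra is a Hodge substructure of $\operatorname{End}(\cV_s)$. The local period map sends a neighbourhood of $s$ in $S_1$ into the orbit $\bH(\CC) \cdot F^2_s$. See~\cite{And} and~\cite[Chapter III]{GGK}.
\item (Ax-Schanuel.) Suppose that $\bH = \bG$. If a germ of a holomorphic curve is Zariski dense in $S_1$, then its horizontal lifts to the principal $\bG$-bundle of frames of $\cV$ have Zariski closure of dimension at least $\dim \bG + 1$~\cite[Theorem A]{BSCFN}.
\end{enumerate}
\end{fact}

By the \emph{group of a leaf} we mean the group $\bH$ of the smooth locus of the Zariski closure of its projection to $S$.

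\begin{lem}
\label{lem:full}
There is a leaf with group $\bG$. Every such leaf is Zariski dense in $\cY$, and its period curve is Zariski dense in $\check{D}_z$.
\end{lem}

\begin{proof}
Take $(s,z) \in \cY$ with $s$ Hodge generic and the period map immersive at $s$. By Fact~\ref{fact:hodge}(1), the group of the leaf through $(s,z)$ is nontrivial and normal in $\bG$. Since $b \geq 5$, it is $\bG$.

Along any leaf with group $\bG$, choose a flat frame $\Pi : V \to \cV_s$, so that $z = \Pi z_1$ for a constant vector $z_1$. By Fact~\ref{fact:hodge}(2), the curve $(s,\Pi)$ has Zariski closure of dimension at least $\dim \bG + 1$. The map $(s,\Pi) \mapsto (s, \Pi z_1)$ has fibres of dimension $\dim \bG - (b-1)$, so the closure of the leaf has dimension at least $b$. The map $(s,\Pi) \mapsto \Pi^{-1} F^2_s$ has fibres of dimension $g + 1 + \dim \bG - \dim \check{D}$, so the closure of the period curve has dimension at least $\dim \check{D} - g$.
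\end{proof}

\begin{prop}
\label{prop:leaves}
There is a dense Zariski open set $\cY_0 \subseteq \cY$ such that every leaf meeting $\cY_0$ is either Zariski dense or a Hodge leaf.
\end{prop}

\begin{proof}
The connected semisimple subgroups of $\bG_\CC$ fall into finitely many conjugacy classes~\cite{Rich}, and the orbits in $\check{D}$ of any one of them form a constructible family. So there is an $m$ such that the closure of every such orbit is cut out by forms of degree $m$ in the Pl\"ucker embedding.

Let $\cY_0$ be the set of $(s,z)$ such that every form of degree $m$ which vanishes on the period curve through $(s,z)$ vanishes on $\check{D}_z$. It is nonempty by Lemma~\ref{lem:full}. To see that it is open, choose local algebraic generators $\xi$ of $\cF$ and $\omega$ of $\bigwedge^g F^2$. The values at $(s,z)$ of the sections $\nabla_\xi^j (\omega^m)$ of $\operatorname{Sym}^m \bigwedge^g \cV$, for $j \geq 0$, have the same span as the Veronese image of the period curve. This span lies in that of $\check{D}_z$, whose dimension does not depend on $(s,z)$. So $\cY_0$ is defined by a lower bound on the rank of a family of algebraic sections.

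Consider a leaf meeting $\cY_0$, with group $\bH$. By Lemma~\ref{lem:full} it suffices to show that either $\bH = \bG$ or the leaf is a Hodge leaf. Choose a point $(s,z) \in \cY_0$ of the leaf with $s$ smooth on the closure of its projection. By Fact~\ref{fact:hodge}(1) and the choice of $m$,
\begin{equation}
\label{eq:orbit}
\check{D}_z \subseteq \overline{\bH(\CC) \cdot F^2_s} \text{ .}
\end{equation}

Write $V = V^{2,0} \oplus V^{1,1} \oplus V^{0,2}$ for the Hodge decomposition at $s$, and identify the Lie algebra $\fg$ of $\bG$ with $\bigwedge^2 V$. We shall use twice that if $U_1$ and $U_2$ are orthogonal, nonzero and nondegenerate, then $U_1 \wedge U_2$ generates the Lie algebra $\bigwedge^2 (U_1 \oplus U_2)$. This follows from $[u \wedge w, u' \wedge w] = \pm Q(w,w) \, u \wedge u'$ for $u$ and $u'$ orthogonal to $w$.

The tangent space to $\check{D}$ at $F^2_s$ is $(V^{0,2} \wedge V^{1,1}) \oplus \bigwedge^2 V^{0,2}$. The tangent space to $\check{D}_z$ contains $V^{0,2} \wedge B$, where $B$ is the hyperplane $V^{1,1} \cap z^\perp$ of $V^{1,1}$. The complex Lie algebra $\fh$ of $\bH$ is the sum of its Hodge components and is stable under complex conjugation. So~\eqref{eq:orbit} gives
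$$V^{0,2} \wedge B \subseteq \fh \quad \text{ and } \quad V^{2,0} \wedge \overline{B} \subseteq \fh \text{ .}$$
The space $B_0 := B \cap \overline{B}$ is nonzero because $h^{1,1} \geq 3$, and it is nondegenerate because it is defined over the reals. Hence $\fh$ contains $\bigwedge^2 U$, where $U := V^{2,0} \oplus B_0 \oplus V^{0,2}$. Note that $\bigwedge^2 U$ acts irreducibly on $U$.

Suppose that $B \neq \overline{B}$. Then $U^\perp$ has a basis $\beta, \overline{\beta}$ with $\beta \in B$. As $\fh$ contains a nonzero element of $U \wedge \beta$, it contains all of $U \wedge \beta$, and likewise $U \wedge \overline{\beta}$. So $\fh \supseteq U \wedge U^\perp$ and $\fh = \fg$.

Suppose that $B = \overline{B}$. Then $U$ is a hyperplane, and $\fg / \bigwedge^2 U \cong U$ is irreducible. So $\bH = \bG$ or $\bH = \SO(U)$. In the latter case,~\eqref{eq:orbit} says that every isotropic $g$-plane in $z^\perp$ lies in $U$. These planes span $z^\perp$, so $U = z^\perp$. Thus $z$ spans the space of vectors fixed by $\bH$, which is defined over $\QQ$, and the leaf is a Hodge leaf.
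\end{proof}

Recall that a strongly minimal set $X$, defined over a finitely generated differential field $F$, is $\aleph_0$-categorical when $X \cap \acl(F, a_1, \ldots, a_n)$ is finite for all $a_1, \ldots, a_n \in X$. We say that a minimal type over $F$ is \emph{preserved by infinitely many finite correspondences} if infinitely many of its realizations are algebraic over $F$ and a single realization. Hecke correspondences give this property to the types attached to arithmetic groups in~\cite{FrSc, CFN, PiSc, BSCFN}.

\begin{thm}
\label{thm:hodge}
Let $\VV$ be suitable. There is a strongly minimal set $X \subseteq \cY(\cU)$ of order $b - 1$, defined over $A = \CC(t)^\alg$, with the following properties.
\begin{enumerate}
\item The points of $X$ which are not algebraic over $A$ are independent over $A$.
\item Infinitely many points of $X$ are algebraic over $A$, and each of them parametrizes a Hodge leaf.
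\item The set $X$ is trivial and not $\aleph_0$-categorical.
\item The set $X$ is orthogonal to every minimal type preserved by infinitely many finite correspondences.
\end{enumerate}
\end{thm}

\begin{proof}
Let $Y \subseteq \cY_0$ be a dense affine open set on which $\cF$ is generated by a nowhere vanishing vector field $v$. There is a Zariski dense leaf by Lemma~\ref{lem:full}, so $v$ has no nonconstant rational first integral. By Proposition~\ref{prop:leaves}, a proper invariant subvariety of $Y$ is covered by the countably many Hodge leaves, so it is the trace on $Y$ of one of them. By Lemma~\ref{lem:dense}, infinitely many Hodge leaves meet $Y$. Let $X$ be one of the strongly minimal sets of Corollary~\ref{cor:foliation}(2). That corollary gives (1), (2) and triviality.

Let $F \subseteq A$ be a finitely generated differential field containing $t$ over which $X$ is defined. Being trivial, $X$ is orthogonal to $C$. So a point of $X$ which is algebraic over $\CC(t)$ is already algebraic over $F$. Thus $X \cap \acl(F)$ is infinite, which proves (3).

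By (1), the structure induced on $X$ over $A$ is that of a pure set in which the algebraic points are named. As $X$ is stably embedded, for any algebraically closed differential field $M \supseteq A$, distinct points of $X$ which are not algebraic over $M$ remain independent over $M$. Suppose that a minimal type $p$ over such an $M$ is nonorthogonal to $X$. By Fact~\ref{fact:stability}(5), a realization $a$ of $p$ is interalgebraic over $M$ with some $x \in X$. If $a^* \in \acl(Ma)$ also realizes $p$, then an automorphism over $M$ taking $a$ to $a^*$ takes $x$ into $\acl(Mx)$, and so fixes $x$. Hence $a^*$ is one of the finitely many conjugates of $a$ over $Mx$. This proves (4).
\end{proof}

It remains to exhibit suitable variations. The next corollary completes the proof of Theorem~\ref{thm:intro-NL}.

\begin{cor}
\label{cor:surfaces}
Let $d \geq 5$ and $g := \binom{d-1}{3}$. Let $S$ be the set of smooth members of a general linear system of dimension $g + 1$ of surfaces of degree $d$ in $\PP^3$. After passing to an \'etale cover of $S$ of degree at most two, the primitive second cohomology is a suitable variation of rank $d^3 - 4d^2 + 6d - 3$, and Theorem~\ref{thm:hodge} applies to it.
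\end{cor}

\begin{proof}
The rank is as stated, $h^{2,0} = g$, and $h^{1,1} \geq 3$. The monodromy group of the family of all smooth surfaces of degree $d$ is Zariski dense in the orthogonal group~\cite{Beau}. By the Zariski-Lefschetz theorem, the same holds for $S$. We pass to the cover on which the determinant is trivial.

By the infinitesimal Torelli theorem~\cite[Section 6.3]{Voi}, the kernel of the differential of the period map of the full family is the tangent space to the $\operatorname{PGL}_4$-orbit, of dimension $15$. The codimension of $S$ is $2d^2 \geq 15$, so the period map of a general $S$ is generically an immersion.

In the full family, $\theta_z$ is surjective for some $(s,z)$ by~\cite{CHM, Kim}; see also~\cite[Section 5.3.4]{Voi}. This is an open condition, and it persists on a general tangent subspace of dimension $g + 1$. So it holds for a general $S$.
\end{proof}

\begin{Rk}
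For quintic surfaces, $X$ has order $51$ and $\bG(\mathbb{R})$ is $\SO(8,44)$. For every $d \geq 5$, both indices of the signature exceed two, so $\bG$ is not the derived group of any Shimura datum. What makes $\aleph_0$-categoricity fail here is the density of the typical Hodge locus. We do not know whether every trivial strongly minimal set with infinitely many algebraic points comes from Hodge theory in some such way. By Corollary~\ref{cor:foliation}, an answer would have to account for every foliation by curves whose proper invariant subvarieties are a countable infinity of algebraic leaves.
\end{Rk}

\end{document}
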